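\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}{Corollary}
\renewcommand{\themaincor}{\Roman{maincor}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{exap}[thm]{Example}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\F}{\mathscr{F}}

\title{Uniform Spectral Gap for Mostly Contracting Random Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
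\maketitle

\begin{abstract}
We prove that the twisted Koopman operators of the two main families of mostly contracting random maps have a spectral gap that is uniform in the frequency. The first family consists of random $C^2$ diffeomorphisms of the circle with no common invariant measure, twisted by the logarithm of the derivative. Here the gap holds unless the maps preserve an affine structure along a closed invariant set. In particular it holds for every minimal system, and this is false in class $C^{1+\epsilon}$ for $\epsilon<1$. The second family consists of projective actions of linear cocycles, twisted by the logarithm of the norm. Here we determine exactly when the gap holds; it does for every strongly irreducible and proximal cocycle. We also obtain the gap for the Iwasawa cocycle of Zariski dense random walks on all real semisimple groups, which was known for split groups.

As consequences, the stationary measures of these circle maps have power Fourier decay, the local limit theorem holds on exponentially small intervals, and the renewal theorem holds with an exponential error. The noise needs only an exponential moment and may be finitely supported. The proof uses no sum-product estimate and no doubling property of stationary measures.
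\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{From a spectral gap to a uniform spectral gap}

Barrientos and Malicet~\cite{BM} call a Lipschitz random map \emph{mostly contracting} if all its stationary measures have negative maximal Lyapunov exponent. They prove that, under an exponential moment, the annealed Koopman operator of such a map is quasi-compact on H\"older functions. In this way they extend Le Page's theory of random matrix products~\cite{LP} to reducible cocycles and to circle diffeomorphisms; see also~\cite{BM2}.

Quasi-compactness controls the characteristic function $\E\, e^{ibS_n}$ of a Birkhoff sum for bounded frequencies $b$. This is enough for the central limit theorem and for large deviations. To describe $S_n$ at small scales one needs exponential decay in $n$ at a rate independent of $b$. For sums of independent discrete variables there is no such rate, because the characteristic function is almost periodic. We show that for circle diffeomorphisms and for matrices there is one, apart from explicit exceptions.

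\subsection{Twisted Koopman operators}

Let $(\Omega,\PP)$ be a Bernoulli product space and let $X$ be a compact metric space. A \emph{random map} is a measurable family $f_\omega:X\to X$ that depends only on the coordinate $\omega_0$. We put $f^n_\omega=f_{\omega_{n-1}}\circ\dots\circ f_{\omega_0}$. A closed set $K$ is \emph{invariant} if $f_\omega(K)\subset K$ almost surely, and $f$ is \emph{minimal} if $X$ is the only non-empty closed invariant set.

Given a potential $c_\omega:X\to\R^p$, also depending only on $\omega_0$, and $z=a+ib\in\C^p$, define
\[
S_n(x)=\sum_{j=0}^{n-1}c_{\omega_j}(f^j_\omega(x)),\qquad
P_z\varphi(x)=\E\big[e^{z\cdot c_\omega(x)}\varphi(f_\omega(x))\big].
\]
Thus $P=P_0$ is the annealed Koopman operator, and $P_z^n1(x)=\E\,e^{z\cdot S_n(x)}$. We write $\|\cdot\|_\alpha=\|\cdot\|_\infty+|\cdot|_\alpha$ for the norm of the H\"older space $C^\alpha(X)$, and use the same symbol for the operator norm.

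\begin{defi}\label{def:gap}
The pair $(f,c)$ has a \emph{uniform spectral gap} if for every small enough $\alpha>0$ and every $b_0>0$ there are $a_0>0$, $C>0$ and $\tau<1$ such that
\begin{equation}\label{eq:gap}
\|P^n_{a+ib}\|_\alpha\le C(1+|b|)^C\,\tau^n\qquad\text{for all } n\ge0,\ |a|\le a_0,\ |b|\ge b_0 .
\end{equation}
\end{defi}

Estimates of this type were introduced by Dolgopyat~\cite{Do} in the study of Anosov flows.

\subsection{Random circle diffeomorphisms}

Let $f$ be a random map of $C^2$ diffeomorphisms of $\Sone=\R/\mathbb Z$. We say that $f$ is \emph{affine along} a non-empty closed invariant set $K$ if there is a continuous function $h:K\to\R$ such that, almost surely,
\begin{equation}\label{eq:affine}
f_\omega''/f_\omega'+f_\omega'\cdot h\circ f_\omega=h\quad\text{on }K .
\end{equation}
This happens, for instance, if the maps are affine near $K$ in some $C^2$ chart.

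\begin{mainthm}\label{thmA}
Let $f$ be a random map of $C^2$ diffeomorphisms of the circle with no common invariant probability measure, and suppose that
\[
\E\max\{\|f_\omega'\|_\infty,\|(f_\omega^{-1})'\|_\infty,\|f''_\omega\|_\infty\}^\beta<\infty\quad\text{for some }\beta>0 .
\]
If $f$ is not affine along any non-empty closed invariant set, then $(f,\log|f'|)$ has a uniform spectral gap. This last hypothesis always holds when $f$ is minimal.
\end{mainthm}

The hypothesis on invariant sets cannot be dropped. If $f$ consists of finitely many maps that restrict to affine contractions of an interval, then $S_n$ is, on that interval, a sum of independent discrete variables. The regularity cannot be lowered to the class $C^{1+\epsilon}$ in which the limit theorems of~\cite{BM} hold.

\begin{exap}
Given $\epsilon<1$, a Cantor function provides a $C^{1+\epsilon}$ diffeomorphism $g$ whose derivative is positive, non-constant, and locally constant outside a closed null set. Let $f_\theta(x)=g(x+\theta)$, with $\theta$ uniform in $\Sone$. This random map is minimal and has no common invariant measure. The constant function $1$ is an eigenfunction of $P_{ib}$ with eigenvalue $\int (g')^{ib}\,dx$. This is the characteristic function of a purely atomic law, so its modulus has upper limit $1$ as $b\to\infty$. Hence~\eqref{eq:gap} fails.
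\end{exap}

Theorem~\ref{thmA} has the following consequence for stationary measures.

\begin{mainthm}\label{thmB}
Under the hypotheses of Theorem~\ref{thmA}, there are $C,\beta_0>0$ such that every $f$-stationary probability measure $\nu$ satisfies
\[
\Big|\int e^{2\pi ikx}\,d\nu(x)\Big|\le C|k|^{-\beta_0}\qquad\text{for all }k\in\mathbb Z\setminus\{0\}.
\]
\end{mainthm}

For M\"obius transformations, Theorems~\ref{thmA} and~\ref{thmB} are due to Li~\cite{Li22}, who built on Bourgain and Dyatlov~\cite{BD}. For finite, uniformly contracting systems on an interval, the corresponding results were proved by Algom, Rodriguez Hertz and Wang~\cite{ARW} and by Baker and Sahlsten~\cite{BS}. For general random circle diffeomorphisms, stationary measures were known to be H\"older regular, by Gorodetski, Kleptsyn and Monakov~\cite{GKM}. We are not aware of an earlier result on their Fourier coefficients.

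\subsection{Locally constant linear cocycles}

Let $A:\Omega\to\mathrm{GL}(m,\R)$ depend only on $\omega_0$, and assume the exponential moment condition
\begin{equation}\label{eq:moment}
\E\max\{\|A\|,\|A^{-1}\|\}^\beta<\infty\quad\text{for some }\beta>0 .
\end{equation}
Let $f_A$ be the induced random map of $P(\R^m)$. We represent points of projective space by unit vectors and put $c_A(x)=\log\|A(\omega)x\|$.

By~\cite[\S1.10]{BM}, $f_A$ is mostly contracting if and only if $\lambda_1(A)>\lambda_2(A)$ and the restriction of $A$ to every non-zero invariant subspace has top exponent $\lambda_1(A)$. In that case there is a unique stationary measure. Its support spans an invariant subspace $F$, called the \emph{pinnacle}.

\begin{mainthm}\label{thmC}
Suppose that $A$ satisfies~\eqref{eq:moment} and that $f_A$ is mostly contracting.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\dim F\ge2$, then $(f_A,c_A)$ has a uniform spectral gap. In particular, this holds for every strongly irreducible and proximal cocycle in dimension $m\ge2$.
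\item If $\dim F=1$, then $(f_A,c_A)$ has a uniform spectral gap if and only if Cram\'er's condition $\limsup_{|b|\to\infty}\big|\E\,\|A|_F\|^{ib}\big|<1$ holds.
\end{enumerate}
\end{mainthm}

The method also applies to vector-valued potentials.

\begin{mainthm}\label{thmD}
Let $G$ be a non-compact connected linear semisimple Lie group. Let $\mu$ be a probability measure on $G$ with an exponential moment, whose support generates a Zariski dense subsemigroup. Then the action of the $\mu$-random walk on the flag variety of $G$, with the Iwasawa cocycle as potential, has a uniform spectral gap.
\end{mainthm}

For groups that are split over $\R$, Theorem~\ref{thmD} is due to Li~\cite{Li22}. He deduces it from Fourier decay on the flag variety, which in turn rests on a discretized sum-product estimate. Theorem~\ref{thmD} adds the non-split groups, such as $\mathrm{SL}(m,\C)$, $\mathrm{SO}(m,1)$ and $\mathrm{Sp}(m,1)$, and Theorem~\ref{thmC} makes no assumption on the Zariski closure. For general strongly irreducible and proximal walks, Boyer~\cite{Bo} obtained weaker high-frequency estimates, which give a polynomial rate in the renewal theorem. In the uniformly hyperbolic setting of Anosov subgroups, Dolgopyat estimates were proved by Chow and Sarkar~\cite{CS}.

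We do not extend the Fourier decay theorem of~\cite{Li22} to non-split groups.

\begin{question}
In the setting of Theorem~\ref{thmD}, does the stationary measure have power Fourier decay?
\end{question}

\subsection{Local limit and renewal theorems}

In the next statement, $\lambda$ and $\sigma^2$ are the asymptotic mean and variance of $S_n$. In both cases considered, $\sigma>0$ by~\cite[\S\S1.10--1.11]{BM}.

\begin{maincor}\label{corI}
Let $S_n(x)=\log|(f^n_\omega)'(x)|$ for a minimal random map as in Theorem~\ref{thmA}, or let $S_n(x)=\log\|A^n(\omega)x\|$ for a cocycle as in Theorem~\ref{thmC}\textup{(a)}. There is $c_0>0$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \textbf{Local limit theorem.} Uniformly in $x$, in $u\in\R$ and in $e^{-c_0n}\le h\le1$,
\[
\PP\big(S_n(x)-n\lambda\in[u,u+h]\big)=\frac{h}{\sigma\sqrt{2\pi n}}\Big(e^{-u^2/(2\sigma^2n)}+o(1)\Big).
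\]
\item \textbf{Renewal theorem.} If $\lambda\ne0$ and $\psi\in C^\infty_c(\R)$, then, uniformly in $x$,
\[
\sum_{n\ge0}\E\,\psi(S_n(x)-u)=\frac1{|\lambda|}\int\psi+O(e^{-c_0|u|})\qquad\text{as }\lambda u\to+\infty .
\]
\end{enumerate}
\end{maincor}

For matrices and intervals of fixed length, (a) goes back to Le Page~\cite{LP}; see~\cite{GQX} for a recent version for the operator norm. The exponential scale in (a) is optimal up to the value of $c_0$, since for finitely supported noise $S_n(x)$ takes at most exponentially many values.

\subsection*{Organization of the paper}

In \S\ref{s:setting} we put circle maps and matrices in a common framework. In \S\ref{s:dom} we adapt Dolgopyat's idea of bounding $P_z^n\varphi$ by a positive function that is damped wherever cancellation occurs. The set where no cancellation occurs turns out to contain no two points at distance about $1/|b|$.

At this stage the classical argument uses a doubling property of the reference measure, which is not available for our stationary measures. In~\cite{ARW,BS} the same difficulty is met by disintegrating the measure, using uniform contraction. We prove instead, in \S\ref{s:avoid}, a large deviation estimate: a random orbit spends a definite fraction of its time outside any prescribed sequence of such sets. The reason is that the position at time $t$, seen at scale $1/|b|$, reflects the macroscopic position at an earlier time $s(t)$, and the latter cannot be predicted from the maps applied after time $s(t)$.

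Theorems~\ref{thmA}, \ref{thmC} and~\ref{thmD} are proved in \S\ref{s:proofs}. Theorem~\ref{thmB} and Corollary~\ref{corI} are proved in \S\ref{s:appl}. Appendix~\ref{s:app} contains two elementary probabilistic lemmas.

\section{Contraction and non-integrability}\label{s:setting}

This section fixes the notation and collects the properties of the dynamics that are used later.

\subsection{Setting and notation}

We work in one of the following two settings.

\smallskip
\noindent\textbf{The circle setting.} Here $X=\Sone$ with its usual distance $d=d_1$, $p=1$, and $c_\omega=\log|f'_\omega|$. The map $f$ is as in Theorem~\ref{thmA} and is not affine along any non-empty closed invariant set. By~\cite[\S\S1.4 and 1.11]{BM}, $f$ is mostly contracting, and there is $j_0$ with $\E\log|(f^{j_0}_\omega)'(x)|\le-1$ for every $x$. We also use the main result of~\cite{GKM}: there are $C,\gamma_0>0$ and $q_0<1$ such that
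\begin{equation}\label{eq:GKM}
\PP\big(f^n_\omega(x)\in B(y,\delta)\big)\le C\delta^{\gamma_0}\qquad\text{for all }x,y,n\text{ and all }\delta>q_0^n .
\end{equation}
In particular, every stationary measure satisfies $\nu(B(y,\delta))\le C\delta^{\gamma_0}$.

\smallskip
\noindent\textbf{The linear setting.} Here $A_1,\dots,A_p$ are locally constant cocycles on Euclidean spaces $V_1,\dots,V_p$ of dimension at least two. Each is strongly irreducible, has $\lambda_1>\lambda_2$, and satisfies~\eqref{eq:moment}. The space $X$ is a closed invariant subset of $\prod_iP(V_i)$. We put
\[
d_i(x,y)=\|x^i\wedge y^i\|,\qquad d=\sum_id_i,\qquad c_\omega(x)=\big(\log\|A_i(\omega)x^i\|\big)_{i\le p}.
\]
The following facts are classical~\cite[Chap.~III]{BL}.
\begin{itemize}
\item The stationary measure on $P(V_i)$ gives no mass to hyperplanes.
\item $\frac1n\E\log\|A_i^nx\|\to\lambda_1(A_i)$, uniformly over unit vectors $x$.
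\item $(A_i^n)^TA_i^n/\|A_i^n\|^2$ converges almost surely to the orthogonal projection onto a random line $\R\xi_i$, whose law gives no mass to hyperplanes.
\end{itemize}
We assume in addition that
\begin{equation}\label{eq:indep}
\sum_{i=1}^p\frac{\langle\xi_i,v_i\rangle}{\langle\xi_i,x^i\rangle}\ \text{ is not almost surely constant, if }x\in X,\ v_i\perp x^i,\ (v_i)_i\ne0 .
\end{equation}
For $p=1$ this is automatic, because a constant value would confine $\xi_1$ to a hyperplane.

\smallskip
In both settings, fix a random variable $\ell=\ell(\omega_0)\ge2$ with a finite moment of some positive order. We choose it so that $|c_\omega|\le\log\ell$, and so that $f_\omega^{\pm1}$ and the $i$-th component of $c_\omega$ are $\ell$-Lipschitz for $d_i$. In the linear setting we also require $\ell\ge\|A_i\|\|A_i^{-1}\|$. We write
\[
\ell_j=\ell(\omega_j),\qquad f_{s,t}=f_{\omega_{t-1}}\circ\dots\circ f_{\omega_s},\qquad x_t=f_{0,t}(x),\qquad \F_t=\sigma(\omega_0,\dots,\omega_{t-1}).
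\]
To a frequency $b\in\R^p$ we attach
\[
\rho^0_b=\sum_i|b_i|\,d_i\qquad\text{and}\qquad\rho_b=d+\rho^0_b .
\]

We also need the \emph{contraction factors} $R^i_{s,t}(y)$ of $f_{s,t}$. In the circle setting, $R^1_{s,t}(y)=|f_{s,t}'(y)|$. In the linear setting, $R^i_{s,t}(y)$ is the ratio of the second to the first singular value of $A_i(\omega_{t-1})\cdots A_i(\omega_s)$, and does not depend on $y$. In both cases $R^i_{t,t}=1$, and
\begin{equation}\label{eq:step}
R^i_{s,t}(y)\ge\ell_s^{-1}\,R^i_{s+1,t}(f_{\omega_s}(y)).
\end{equation}
Throughout, $C$ denotes a constant that may change from line to line.

\subsection{Contraction on average}

\begin{lem}\label{lem:contr}
For every small $\gamma>0$ there are $C>0$ and $q<1$ such that the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $s\le t$ and $j\ge0$, $\ \E\big[(R^i_{s,t+j}(x_s)/R^i_{s,t}(x_s))^\gamma\mid\F_t\big]\le Cq^j$.
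\item For every $n$ there is $b(n)$ such that, if $|b|\ge b(n)$ and $\rho_b(x,y)\le1$, then
\[
\E\,\rho_b(x_n,y_n)^\gamma\le Cq^n\rho_b(x,y)^\gamma .
\]
\end{enumerate}
\end{lem}

\begin{proof}
In the circle setting, (a) follows from Lemma~\ref{lem:mom}. For fixed $n$, dominated convergence shows that $\E(d(x_n,y_n)/d(x,y))^\gamma-\E|f_{0,n}'(x)|^\gamma$ tends to zero uniformly as $d(x,y)\to0$. Since $\rho_b\le1$ forces $d\le1/|b|$, this gives (b).

In the linear setting, write $R(M)=\|\wedge^2M\|/\|M\|^2$ for the ratio of the first two singular values, and let $u$ be a top left singular vector of $M$. For every invertible $B$,
\[
\frac{R(BM)}{R(M)}\le\frac{\|\wedge^2B\|}{\|Bu\|^2},\qquad
\frac{d(Bx,By)}{d(x,y)}\le\frac{\|\wedge^2B\|}{\|Bx\|\,\|By\|}.
\]
For $B=A_i^j$, the expected logarithm of each right-hand side is $j(\lambda_2-\lambda_1)+o(j)$, uniformly in the vectors. So Lemma~\ref{lem:mom} gives (a), and also $\E\,d_i(x_n,y_n)^\gamma\le Cq^nd_i(x,y)^\gamma$ for all $x,y$. Summing over $i$ gives (b).
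\end{proof}

In the circle setting we use the classical distortion estimate of Schwartz. For $s\le n\le\infty$, put
\[
\Sigma_{s,n}(y)=\sum_{s\le j<n}\ell_j|f'_{s,j}(y)| .
\]
If $\Sigma_{s,n}(y)\,d(y,y')\le1/10$, then for $s\le t\le n$,
\begin{equation}\label{eq:dist}
\big|\log|f'_{s,t}(y')|-\log|f'_{s,t}(y)|\big|\le2\,\Sigma_{s,n}(y)\,d(y,y')<\log2 .
\end{equation}
Indeed, suppose that~\eqref{eq:dist} holds before time $t$ on the arc from $y$ to $y'$. Then the image of this arc under $f_{s,j}$ has length at most $2|f'_{s,j}(y)|\,d(y,y')$ for $j<t$, and summing over $j$ gives~\eqref{eq:dist} at time $t$. By Lemma~\ref{lem:contr}(a), for small $\gamma$,
\begin{equation}\label{eq:Sigma}
\sup_y\E\,\Sigma_{0,\infty}(y)^\gamma<\infty .
\end{equation}

\subsection{Synchronization and non-concentration}

A \emph{$\delta$-small set} is a closed ball of radius $\delta$ in the circle setting. In the linear setting it is a set $\{y:|\langle u,y^i\rangle|\le\delta\}$, where $u$ is a unit vector in some $V_i$. In both cases, the $\delta$-neighborhood of a $\delta$-small set lies in a $3\delta$-small set.

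\begin{lem}\label{lem:small}
Let $\varepsilon>0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is $\delta_0>0$ such that, for every $\delta>0$ and all large $k$, $\ \PP(d(x_k,y_k)>\delta)\le\varepsilon$ whenever $d(x,y)\le\delta_0$.
\item There is $\delta>0$ such that, for all large $k$, $\ \PP(x_k\in Y)\le\varepsilon$ for every $x$ and every $3\delta$-small set $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
On the circle, \eqref{eq:dist} and~\eqref{eq:Sigma} give $d(x_k,y_k)\le2|f'_{0,k}(x)|$ with probability at least $1-\varepsilon/2$, provided that $\delta_0$ is small. So (a) follows from Lemma~\ref{lem:contr}(a). Item (b) follows from~\eqref{eq:GKM}.

In the linear setting, (a) follows from the global contraction of each $d_i$ obtained above. By compactness, the stationary measures give uniformly small mass to thin neighborhoods of hyperplanes. Comparing $x_k$ with an orbit whose starting point has stationary law gives (b).
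\end{proof}

\subsection{Non-integrability}

\begin{lem}\label{lem:UNI}
There is $\kappa\in(0,1/2)$ such that, for every large $L$, there is $r_L>0$ with the following property. If $d(x,y)\le r_L$ and $\rho_b^0(x,y)\le\kappa$, then
\[
\big|\E\,e^{ib\cdot(S_L(y)-S_L(x))}\big|\le1-\kappa\,\rho_b^0(x,y)^2 .
\]
\end{lem}

\begin{proof}
Consider the compact set of pairs $(x,v)$, where $x\in X$, each $v_i$ is tangent to the $i$-th factor at $x^i$, and $\sum\|v_i\|=1$. Let $Y_L(x,v)=\sum_iDS_L^i(x)v_i$. We first show that $Y_L(x,v)$ converges in probability, uniformly in $(x,v)$, to a variable $Y(x,v)$ whose law is continuous in $(x,v)$ and is never a Dirac mass.

In the linear setting, $DS^i_L(x)v_i=\langle A_i^Lv_i,A_i^Lx^i\rangle/\|A_i^Lx^i\|^2$. So the limit $Y(x,v)$ is the sum in~\eqref{eq:indep}. The convergence is uniform because $\sup_x\PP(|\langle\xi_i,x^i\rangle|\le\delta)\to0$ as $\delta\to0$.

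In the circle setting, $Y(x,\pm1)=\pm N(\omega,x)$, where
\[
N(\omega,x)=\sum_{j\ge0}\frac{f''_{\omega_j}}{f'_{\omega_j}}(x_j)\,f'_{0,j}(x).
\]
The $\gamma$-th moments of the terms decay exponentially, uniformly in $x$. This gives the uniform convergence and the continuity. Let $K$ be the set of points $x$ at which $N(\cdot,x)$ is almost surely equal to a constant $h(x)$. Then $K$ is closed and $h$ is continuous on $K$. Writing $\omega'$ for the shift of $\omega$, which is independent of $\omega_0$, we have
\[
N(\omega,x)=\frac{f''_\omega}{f'_\omega}(x)+f'_\omega(x)\,N(\omega',f_\omega(x)).
\]
Hence for each $x\in K$, almost surely, $f_\omega(x)\in K$ and~\eqref{eq:affine} holds at $x$. Using a countable dense subset of $K$, we see that $K$ is invariant and that~\eqref{eq:affine} holds on $K$. By hypothesis, $K$ is empty.

Now denote independent copies by a tilde. By compactness there is $\kappa_0\in(0,1/2)$ with
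\[
\PP\big(2\kappa_0<|Y(x,v)-\tilde Y(x,v)|<1/(2\kappa_0)\big)\ge2\kappa_0\qquad\text{for all }(x,v).
\]
Put $\Delta=b\cdot(S_L(y)-S_L(x))$ and $\rho=\rho_b^0(x,y)$, which we may assume to be positive. Let $v_i=b_id_i(x,y)u_i/\rho$, where $u_i$ is the unit tangent vector pointing from $x^i$ to $y^i$. Since $S_L$ is of class $C^1$, for fixed $L$ the difference $\Delta/\rho-Y_L(x,v)$ tends to zero in probability as $d(x,y)\to0$, uniformly in $x,y,b$. So for $L$ large and $d(x,y)\le r_L$,
\[
\PP\big(\kappa_0\rho\le|\Delta-\tilde\Delta|\le\rho/\kappa_0\big)\ge\kappa_0 .
\]
If $\rho\le\kappa_0$, this gives $1-|\E e^{i\Delta}|^2=\E(1-\cos(\Delta-\tilde\Delta))\ge\kappa_0^3\rho^2/3$. Take $\kappa=\kappa_0^3/6$.
\end{proof}

\section{Dominating functions}\label{s:dom}

This section bounds $P_z^n\varphi$ in terms of the time that a random orbit spends outside certain deterministic sets. The scheme comes from~\cite{Do}. We dominate $|\varphi|^2$ rather than $|\varphi|$. The Cauchy--Schwarz inequality then separates the contraction on average from the dominating function, so no regularity of the latter is required.

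\begin{prop}\label{prop:dom}
Fix a small $\alpha>0$ and let $\eta>0$. For every large $L$ there are $\varepsilon,a_0,b_1>0$ with the following property. Let $|a|\le a_0$, $|b|\ge b_1$, $n\ge0$ and $\|\varphi\|_\alpha\le1$. Then there are open sets $B_t\subset X$, $0\le t\le n-L$, such that
\begin{equation}\label{eq:coherent}
\big|\E\,e^{ib\cdot(S_L(y)-S_L(x))}\big|\ge1-\eta\qquad\text{for all }x,y\in B_t\text{ with }\rho_b(x,y)\le1,
\end{equation}
and, with $N(x)=\#\{0\le t\le n-L:x_t\notin B_t\}$,
\begin{equation}\label{eq:dom}
\|P^n_{a+ib}\varphi\|_\alpha^2\le C|b|^{2\alpha}e^{C|a|n}\,\sup_x\E\,(1-\varepsilon)^{N(x)/L}.
\end{equation}
\end{prop}

\begin{proof}
Write $z=a+ib$ and $\rho=\rho_b$. Take $C,q$ from Lemma~\ref{lem:contr} with $\gamma=2\alpha$. Fix $\theta\in(q,1)$ and $n_0$ with $Cq^{n_0}\le\theta^{n_0}$, and set
\[
D(x,y)=\sum_{j<n_0}\theta^{-j}\,\E\,\rho(x_j,y_j)^{2\alpha}.
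\]
Then $\rho^{2\alpha}\le D\le C\rho^{2\alpha}$. Moreover, if $\rho(x,y)\le1$ and $|b|$ is large, then $\E\,D(x_1,y_1)\le\theta D(x,y)$. Since $D(x_1,y_1)\le C\ell_0^{2\alpha}D(x,y)$, there is $\theta_1<1$ such that, for such $x,y$ and small $|a|$,
\begin{equation}\label{eq:D}
\E\big[\ell_0^{2|a|}D(x_1,y_1)\big]\le\theta_1D(x,y).
\end{equation}
Fix $\theta_2\in(\theta_1,1)$ and a large constant $K$. We say that $W$ \emph{dominates} $\psi$ if, for all $x,y$,
\[
|\psi(x)|^2\le W(x)\qquad\text{and}\qquad|\psi(x)-\psi(y)|^2\le K^2D(x,y)\,\big(W(x)+W(y)\big).
\]

\begin{claim}\label{claim:cone}
If $W$ dominates $\psi$, then $\max\{|P_z\psi|^2,\theta_2PW\}$ dominates $P_z\psi$.
\end{claim}

\begin{proof}
The first inequality is clear. It implies the second one when $\rho(x,y)>1$, because then $K^2D(x,y)\ge2$. Suppose that $\rho(x,y)\le1$. We have
\[
|e^{z\cdot c_\omega(x)}-e^{z\cdot c_\omega(y)}|\le\ell_0^{|a|}\min\{2,\ell_0\rho(x,y)\}\le2\ell_0^{|a|+\alpha}\rho(x,y)^\alpha .
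\]
By the Cauchy--Schwarz inequality and~\eqref{eq:D},
\begin{align*}
|P_z\psi(x)-P_z\psi(y)|
&\le\E\big[\ell_0^{|a|}|\psi(x_1)-\psi(y_1)|\big]+2\rho(x,y)^\alpha\,\E\big[\ell_0^{|a|+\alpha}|\psi(y_1)|\big]\\
&\le\big(K\sqrt{\theta_1}+C\big)\,D(x,y)^{1/2}\big(PW(x)+PW(y)\big)^{1/2}.
\end{align*}
It suffices to take $K\ge2$ with $K\sqrt{\theta_1}+C\le K\sqrt{\theta_2}$.
\end{proof}

Note that $K$ and $\theta_2$ do not depend on $L$ or $b$. Put $\varphi_t=P_z^{n-t}\varphi$, and define
\[
W_n=1,\qquad W_t=\max\{|\varphi_t|^2,\ \theta_2PW_{t+1}\}\quad(0\le t<n).
\]
Since $d\le\rho$, the function $W_n$ dominates $\varphi$. By Claim~\ref{claim:cone}, each $W_t$ dominates $\varphi_t$. The Cauchy--Schwarz inequality also gives $W_t\le e^{C_0|a|}PW_{t+1}$ for a constant $C_0$. For $0<\varepsilon<(1-\theta_2)/4$, define
\[
B_t=\big\{x:\ |\varphi_t(x)|^2>(1-\varepsilon)P^LW_{t+L}(x)\big\}.
\]

\emph{Proof of~\eqref{eq:dom}.} If $a_0$ is small, then $\theta_2PW_{t+1}\le\theta_2e^{C_0|a|L}P^LW_{t+L}\le(1-\varepsilon)P^LW_{t+L}$. So the functions $V_t=e^{-C_0|a|(n-t)}W_t$ satisfy
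\[
V_t\le PV_{t+1}\ \text{ on }X,\qquad V_t\le(1-\varepsilon)P^LV_{t+L}\ \text{ outside }B_t .
\]
Let $N_t$ be the number of times $j\in[t,n-L]$ at which an orbit started from $x$ at time $t$ lies outside $B_j$. Then $N_t\le L+N_{t+L}$, and $N_t=N_{t+1}$ if $x\in B_t$. Backward induction gives $V_t(x)\le\E(1-\varepsilon)^{N_t/L}$. Since $W_0$ dominates $P_z^n\varphi$ and $D\le C|b|^{2\alpha}d^{2\alpha}$, we obtain~\eqref{eq:dom}.

\emph{Proof of~\eqref{eq:coherent}.} Put $Z_x=e^{ib\cdot S_L(x)}\varphi_{t+L}(x_L)$ and $w_x=P^LW_{t+L}(x)$, so that $\E|Z_x|^2\le w_x$. If $a_0$ is small in terms of $L$ and $\varepsilon$, then
\[
|\varphi_t(x)-\E Z_x|\le\big(\E|e^{a\cdot S_L(x)}-1|^2\big)^{1/2}\sqrt{w_x}\le\varepsilon\sqrt{w_x}.
\]
For $x\in B_t$ it follows that $|\E Z_x|\ge(1-2\varepsilon)\sqrt{w_x}$. Hence $Z_x$ has variance at most $4\varepsilon w_x$.

Let $x,y\in B_t$ with $\rho(x,y)\le1$ and, say, $w_y\le w_x$. Put $\Delta=b\cdot(S_L(y)-S_L(x))$. For $|b|\ge b(L)$, domination and Lemma~\ref{lem:contr}(b) give
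\[
\E|Z_y-e^{i\Delta}Z_x|=\E|\varphi_{t+L}(y_L)-\varphi_{t+L}(x_L)|\le K\big(\E D(x_L,y_L)\big)^{1/2}\sqrt{2w_x}\le Cq^{L/2}\sqrt{w_x}.
\]
Replace $Z_x$ and $Z_y$ by their means and divide by $\E Z_x$. With $\zeta=\E Z_y/\E Z_x$, we get
\[
\E|e^{i\Delta}-\zeta|\le C(q^{L/2}+\sqrt\varepsilon),
\]
where $C$ does not depend on $L$ or $\varepsilon$. For $L$ large and $\varepsilon$ small, the right-hand side is at most $\eta/2$. Then $|\E e^{i\Delta}|\ge|\zeta|-\eta/2\ge1-\eta$.
\end{proof}

\section{Large deviations for visits to sparse sets}\label{s:avoid}

By Lemma~\ref{lem:UNI}, the sets $B_t$ of Proposition~\ref{prop:dom} miss a whole range of distances. This section shows that a random orbit cannot stay in such sets.

\begin{defi}
A set $B\subset X$ is \emph{$(b,\upsilon,r_*)$-sparse} if it contains no two points $x,y$ with $d(x,y)\le r_*$ and $\upsilon\le\rho_b^0(x,y)\le\kappa$.
\end{defi}

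\begin{prop}\label{prop:avoid}
There is $\upsilon>0$ such that, for every $r_*>0$, there are $b_1,C_1,C,c_1>0$ with the following property. Let $|b|\ge b_1$ and $n\ge C_1\log|b|$, and let $B_0,\dots,B_{n-1}$ be open $(b,\upsilon,r_*)$-sparse sets. Then, for every $x\in X$,
\[
\PP\big(\#\{t<n:x_t\in B_t\}>\tfrac35n\big)\le Ce^{-c_1n}.
\]
\end{prop}

The proof occupies the rest of the section. We say that an event holds \emph{with overwhelming probability} if its complement has probability exponentially small in $n$, uniformly in $b$, $x$ and the sets $B_t$.

Put $R_{s,t}(y)=\sum_i|b_i|R^i_{s,t}(y)$. When the argument is omitted, it is $x_s$. By Lemma~\ref{lem:contr}(a) and Markov's inequality, there is $\chi>0$ such that
\begin{equation}\label{eq:chi}
\PP\big(R^i_{s,t+j}\ge e^{-\chi j}R^i_{s,t}\ \text{ for some }i\mid\F_t\big)\le Ce^{-\chi j}.
\end{equation}

\subsection{Matching times}

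Let $r\in(0,1)$ be a level, to be fixed in \S\ref{ss:pull}, and assume that $|b|\ge1/r$. Define
\[
s(t)=\max\{s\le t:\ R_{s,t}\le r\},
\]
when this set is non-empty. Then $s(t)<t$, and $s(t)$ is $\F_t$-measurable. Given constants $H,J,c_2,H_1$, we call a time $t<n$ \emph{regular} if $s=s(t)$ is defined and the following conditions hold.
\begin{enumerate}[label=(R\arabic*)]
\item $r/H<R_{s,t}\le r$.
\item $R_{s,t'}<re^{-\chi(t'-t)}$ for $t+J\le t'\le n$.
\item $\max_iR^i_{s,t}\le|b|^{-c_2}$.
\item In the circle setting, $\Sigma_{s,n}(x_s)\le H_1$.
\end{enumerate}
Let $m=\lceil J+1+\chi^{-1}\log(2H)\rceil$.

\begin{claim}\label{claim:regular}
There are constants $H,J,c_2,H_1$, independent of $r$, such that for large $|b|$ and $n\ge C_1\log|b|$, with overwhelming probability, at most $n/2$ times $t<n$ are not regular. Moreover, each $s$ equals $s(t)$ for at most $m$ regular times $t$.
\end{claim}

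\begin{proof}
The last assertion follows by comparing (R1) at a later time with (R2) at an earlier one. For the first assertion, we discard five sets of times. With overwhelming probability, each has at most $n/10$ elements.

\emph{Times at which $s(t)$ is undefined.} Lemma~\ref{lem:contr}(a) gives $\PP(R_{0,t}>r)\le C(|b|/r)^\gamma q^t\le C|b|^{2\gamma}q^t$. So if $C_1$ is large, then $s(t)$ is defined for all $n/20\le t<n$ with overwhelming probability. We discard the times $t<n/20$.

\emph{Condition} (R2). If it fails at $t$, then $R_{s(t),t'}\ge e^{-\chi(t'-t)}R_{s(t),t}$ for some $t'\in[t+J,n]$. Since $s(t)$ is $\F_t$-measurable, \eqref{eq:chi} bounds the conditional probability of this event given $\F_t$. Lemma~\ref{lem:cover} then provides a suitable $J$.

\emph{Condition} (R1). By~\eqref{eq:step} and the maximality of $s(t)$,
\begin{equation}\label{eq:over}
R_{s,t}>r/\ell_s\qquad\text{whenever }s(t)=s .
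\end{equation}
So (R1) holds if $\ell_{s(t)}\le H$. Comparing~\eqref{eq:over} with (R2), we see that each $s$ equals $s(t)$ for at most $J+1+\chi^{-1}\log\ell_s$ times $t$ satisfying (R2). The number of these times at which (R1) fails is therefore at most
\[
\sum_{s<n}\big(J+1+\chi^{-1}\log\ell_s\big)\mathbf 1_{\{\ell_s>H\}}.
\]
The terms are independent and identically distributed, and have an exponential moment. Choose $H$ so that their mean is less than $1/20$, and apply the Chernoff bound.

\emph{Condition} (R3). For a large constant $\Lambda$, consider the event
\[
\ell_s\cdots\ell_{t-1}>e^{\Lambda(t-s)}\qquad\text{or}\qquad\max_iR^i_{s,t}>e^{-\chi(t-s)}.
\]
Its conditional probability given $\F_s$ is exponentially small in $t-s$. By Lemma~\ref{lem:cover} there is $J'$ such that, for all but $n/10$ times $t$, this event occurs for no $s\le t-J'$. Take such a time $t\ge n/20\ge J'$, and let $s=s(t)$. For some $i$ we have $|b_i|\ge|b|/p$, hence $R^i_{s,t}\le p/|b|$. So $\ell_s\cdots\ell_{t-1}\ge|b|/p$ by~\eqref{eq:step}. Since $\ell_{t-J'}\cdots\ell_{t-1}\le e^{\Lambda J'}$, this forces $t-s\ge J'$ when $|b|$ is large. Therefore $|b|/p\le e^{\Lambda(t-s)}$ and $\max_iR^i_{s,t}\le(p/|b|)^{\chi/\Lambda}$. This gives (R3) with $c_2=\chi/(2\Lambda)$.

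\emph{Condition} (R4). Apply Lemma~\ref{lem:cover} to the events $\ell_{t-1}R^1_{s,t-1}\ge e^{-\chi(t-s)/2}$. We get $J''$ such that, for all but $n/(20m)$ values of $s$, the terms of $\Sigma_{s,n}(x_s)$ beyond the first $J''$ are bounded by a fixed geometric series. If $H'$ is large, then for all but $n/(20m)$ values of $s$ we also have $\ell_s,\dots,\ell_{s+J''}\le H'$. So there is $H_1$ such that $\Sigma_{s,n}(x_s)\le H_1$ for all but $n/(10m)$ values of $s$. Each exceptional value accounts for at most $m$ times $t$ satisfying (R1) and (R2).
\end{proof}

\subsection{Pulling back the sparse sets}\label{ss:pull}

Let $\delta\in(0,1)$, to be chosen in \S\ref{ss:end}, and set
\[
r=\kappa\delta^2/2,\qquad\upsilon=\delta^2r/(2pH).
\]
Let $Y_s$ be the set of points $y\in X$ for which there is a time $t\in(s,n)$ such that $f_{s,t}(y)\in B_t$ and (R1)--(R4) hold with $y$ in place of $x_s$. The set $Y_s$ depends only on $\omega_s,\omega_{s+1},\dots$, and
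\begin{equation}\label{eq:Ys}
\text{if $t$ is regular and }x_t\in B_t,\ \text{ then }x_{s(t)}\in Y_{s(t)} .
\end{equation}

\begin{claim}\label{claim:small}
There is $N_0$, independent of $\delta$, such that each $Y_s$ is covered by $N_0$ sets that are $\delta$-small, provided that $|b|$ is large in terms of $\delta$ and $r_*$.
\end{claim}

\begin{proof}
\emph{The circle setting.} Cover $\Sone$ by $\lceil10H_1\rceil$ arcs of length at most $1/(10H_1)$. Let $y,y'\in Y_s$ lie in the same arc, with associated times $t\le t'$. By (R4) and~\eqref{eq:dist}, $R_{s,t'}(y)>r/(2H)$. So (R2) for $y$ gives $t'-t<m$, and at most $m$ times occur in each arc.

Suppose that $t=t'$ and $d(y,y')\ge\delta$. By (R1) and~\eqref{eq:dist},
\[
\upsilon\le\delta r/(2H)\le|b|\,d(f_{s,t}(y),f_{s,t}(y'))\le2r\le\kappa .
\]
For $|b|\ge1/r_*$ this contradicts the sparseness of $B_t$. Hence the points of one arc associated with one time lie in a ball of radius $\delta$. Take $N_0=m\lceil10H_1\rceil$.

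\emph{The linear setting.} Conditions (R1)--(R3) do not involve $y$, and at most $m$ times $t$ satisfy them. Fix such a time. In each $V_i$, use coordinates in an orthonormal basis of right singular vectors of $A_i(\omega_{t-1})\cdots A_i(\omega_s)$, ordered by decreasing singular value. Then, for all $y,w\in X$,
\[
R^i_{s,t}\,|y^i_1w^i_2-y^i_2w^i_1|\le d_i(f_{s,t}(y),f_{s,t}(w))\le\frac{R^i_{s,t}}{|y^i_1|\,|w^i_1|}.
\]
Let $Z$ be the set of points $y\in f_{s,t}^{-1}(B_t)$ with $|y^i_1|>\delta$ for all $i$. The rest of $f_{s,t}^{-1}(B_t)$ is covered by $p$ sets that are $\delta$-small. Choose $j$ with $|b_j|R^j_{s,t}\ge R_{s,t}/p$. If $y,w\in Z$ and $|y^j_1w^j_2-y^j_2w^j_1|\ge\delta^2$, then
\[
\upsilon\le\rho^0_b(f_{s,t}(y),f_{s,t}(w))\le r/\delta^2\le\kappa,\qquad d(f_{s,t}(y),f_{s,t}(w))\le p\,\delta^{-2}|b|^{-c_2}\le r_* .
\]
This contradicts the sparseness of $B_t$. Now fix $y\in Z$. The linear form $w\mapsto y^j_1w^j_2-y^j_2w^j_1$ has norm at least $\delta$, and its modulus is less than $\delta^2$ on $Z$. So $Z$ lies in one $\delta$-small set. Take $N_0=m(p+1)$.
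\end{proof}

\subsection{Proof of Proposition~\ref{prop:avoid}}\label{ss:end}

Put $\varepsilon=1/(100m)$. Take $\delta_0$ from Lemma~\ref{lem:small}(a), and a finite $\delta_0$-dense set $\mathcal N\subset X$. Take $\delta$ from Lemma~\ref{lem:small}(b), applied with $\varepsilon/(N_0\,\#\mathcal N)$ in place of $\varepsilon$. This fixes $r$ and $\upsilon$, independently of $r_*$. Finally, take $k$ large enough for both parts of that lemma.

For $k\le s<n$, let $y(s)$ be a point of $\mathcal N$ nearest to $x_{s-k}$, and consider the events
\begin{align*}
E_s&=\{\,d(x_s,f_{s-k,s}(y(s)))>\delta\,\},\\
E'_s&=\{\,d(f_{s-k,s}(y),Y_s)\le\delta\ \text{ for some }y\in\mathcal N\,\}.
\end{align*}
If $x_s\in Y_s$, then $E_s$ or $E'_s$ occurs.

The event $E_s$ belongs to $\F_s$, and $\PP(E_s\mid\F_{s-k})\le\varepsilon$. The event $E'_s$ is determined by the coordinates $\omega_j$ with $j\ge s-k$. Given the coordinates with $j\ge s$, the set $Y_s$ is fixed, while $f_{s-k,s}$ is independent of them. So by Claim~\ref{claim:small} and the choice of $\delta$,
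\[
\PP(E'_s\mid\omega_s,\omega_{s+1},\dots)\le\varepsilon .
\]
Restrict $s$ to a residue class modulo $k$. Reveal the coordinates forwards for the events $E_s$, and backwards for the events $E'_s$. In each case, the number of occurrences is stochastically dominated by a binomial variable with success probability $\varepsilon$. By the Chernoff bound, with overwhelming probability,
\[
\#\{s<n:x_s\in Y_s\}\le k+4\varepsilon n\le n/(10m).
\]
By~\eqref{eq:Ys} and Claim~\ref{claim:regular}, the number of times $t<n$ with $x_t\in B_t$ is then at most $n/2+m\cdot n/(10m)=3n/5$. \qed

\section{Proof of Theorems~\ref{thmA}, \ref{thmC} and~\ref{thmD}}\label{s:proofs}

We first combine the two previous sections, and then check the hypotheses in each case.

\begin{thm}\label{thm:both}
In both settings of \S\ref{s:setting}, the pair $(f,c)$ has a uniform spectral gap.
\end{thm}

\begin{proof}
\emph{Large frequencies.} Take $\upsilon$ from Proposition~\ref{prop:avoid}. Apply Proposition~\ref{prop:dom} with $\eta=\kappa\upsilon^2/2$, and with $L$ so large that Lemma~\ref{lem:UNI} also holds. Put $r_*=\min\{r_L,1/2\}$. If $d\le r_*$ and $\rho^0_b\le\kappa$, then $\rho_b\le1$. So~\eqref{eq:coherent} and Lemma~\ref{lem:UNI} show that the sets $B_t$ are $(b,\upsilon,r_*)$-sparse. Set $B_t=\emptyset$ for $t>n-L$. For large $|b|$ and $n\ge C_1\log|b|$, Proposition~\ref{prop:avoid} and~\eqref{eq:dom} give
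\[
\|P^n_{a+ib}\|_\alpha^2\le C|b|^{2\alpha}e^{C|a|n}\big(e^{-c_1n}+(1-\varepsilon)^{2n/(5L)}\big).
\]
For smaller $n$, \eqref{eq:dom} gives $\|P^n_{a+ib}\|_\alpha^2\le C|b|^{2\alpha}e^{C|a|n}$. After decreasing $a_0$, we obtain~\eqref{eq:gap} for $|b|\ge b_1$.

\emph{Bounded frequencies.} This part is standard~\cite{HH}. The map $z\mapsto P_z$ is holomorphic for small $|a|$. Local contraction on average gives $|P_{ib}^n\varphi|_\alpha\le\frac12|\varphi|_\alpha+C_b\|\varphi\|_\infty$ for some $n$. So either $P_{ib}$ has spectral radius less than one, or $P_{ib}\varphi=\zeta\varphi$ for some $\varphi\in C^\alpha(X)$ with $|\zeta|=\|\varphi\|_\infty=1$.

In the second case, let $K=\{|\varphi|=1\}$. For $x\in K$ we have, almost surely, $f_\omega(x)\in K$ and $e^{ib\cdot c_\omega(x)}\varphi(f_\omega(x))=\zeta\varphi(x)$. Hence $|P^n_{ikb}(\varphi^k)|=1$ on $K$ for all $n,k\ge1$. If $b\ne0$, this contradicts the first part for large $k$. So the spectral radius is less than one on the compact set $b_0\le|b|\le b_1$. By continuity, \eqref{eq:gap} holds there for small $|a|$.
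\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}

The first assertion is Theorem~\ref{thm:both}. For the second, we must show that $f$ is not affine along the whole circle. Suppose that it is, and let $\psi:\R\to\R$ be an increasing solution of $\psi''/\psi'=h$. By~\eqref{eq:affine}, $\psi$ conjugates the lifts of almost every $f_\omega$ to affine maps. It also conjugates $x\mapsto x+1$ to an affine map $T$.

If $T$ is a translation, then $\psi'\,dx$ is a finite measure on $\Sone$. Each $f_\omega$ multiplies it by a constant, and hence preserves it. Otherwise $T$ has a unique fixed point. This point is not in the image of $\psi$, and we may assume that it is $0$. The affine maps induced by the $f_\omega$ conjugate $T$ to $T^{\pm1}$, so they fix $0$. Then $|\psi'/\psi|\,dx$ is a finite invariant measure on $\Sone$. Both cases contradict the hypothesis. \qed

\subsection{Proof of Theorem~\ref{thmC}}

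We first treat the restriction to $P(F)$. Every non-zero invariant subspace carries a stationary measure, and so contains $F$. Hence $A|_F$ is irreducible. If $\dim F\ge2$, then $\lambda_1(A|_F)=\lambda_1(A)>\lambda_2(A)\ge\lambda_2(A|_F)$. So $A|_F$ is strongly irreducible by~\cite[Chap.~III, Thm.~6.1]{BL}, and Theorem~\ref{thm:both} applies on $P(F)$ with $p=1$. If $\dim F=1$, then $P_z$ acts on functions on the point $P(F)$ as multiplication by $\E\|A|_F\|^z$. In this case~\eqref{eq:gap} on $P(F)$ is equivalent to Cram\'er's condition.

A uniform spectral gap on $P(\R^m)$ clearly gives one on an invariant point. It remains to pass from $P(F)$ to $P(\R^m)$. By~\cite[\S1.10]{BM}, $f_A$ is globally contracting on average, so $\E\,d(x_n,y_n)^{2\alpha}\le Cq^{2n}d(x,y)^{2\alpha}$ for some $q<1$. It follows that $\E|S_n(x)-S_n(y)|^{2\alpha}\le C\,d(x,y)^{2\alpha}$. The Cauchy--Schwarz inequality then gives $\|P_z^n\varphi\|_\infty\le e^{C|a|n}\|\varphi\|_\infty$ and
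\begin{equation}\label{eq:LY}
|P^n_z\varphi|_\alpha\le Ce^{C|a|n}\big(q^n|\varphi|_\alpha+(1+|b|)^\alpha\|\varphi\|_\infty\big).
\end{equation}
Let $\|\varphi\|_\alpha\le1$ and $\psi=P_z^n\varphi$, and fix $y\in P(F)$. For every $x$,
\[
|\psi(x_n)|\le|\psi(y_n)|+|\psi|_\alpha\,d(x_n,y_n)^\alpha,\qquad|\psi(y_n)|\le C(1+|b|)^C\tau^n .
\]
Therefore $\|P_z^{2n}\varphi\|_\infty\le C(1+|b|)^Ce^{C|a|n}(\tau^n+q^n)$. Applying~\eqref{eq:LY} to $P_z^{2n}\varphi$ gives a bound of the same form for $\|P_z^{3n}\varphi\|_\alpha$. For small $a_0$, this yields~\eqref{eq:gap}. \qed

\subsection{Proof of Theorem~\ref{thmD}}

We recall the following facts from~\cite[Chap.~6]{BQ}. To the simple restricted roots of $G$ correspond irreducible proximal representations $V_1,\dots,V_p$, with adapted Euclidean norms. The flag variety $X$ embeds in $\prod_iP(V_i)$. For $x\in X$, the stabilizers of the lines $x^1,\dots,x^p$ are the $p$ distinct maximal parabolic subgroups containing the stabilizer of $x$. In suitable linear coordinates, the Iwasawa cocycle is $(\log\|gx^i\|)_{i\le p}$. By Zariski density, the cocycles induced by $\mu$ on the $V_i$ are strongly irreducible with $\lambda_1>\lambda_2$. So by Theorem~\ref{thm:both}, it suffices to verify~\eqref{eq:indep}.

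View $\xi_i$ as a line in $V_i^*$. By the Cartan decomposition, the tuple $\xi=(\xi_i)$ lies in the opposite flag variety $Y\subset\prod_iP(V_i^*)$. The complexification $Y_\C$ is a smooth irreducible projective variety on which $G_\C$ acts transitively. The support of the law of $\xi$ is invariant under the inver.ses of the elements of the support of $\mu$, so it is Zariski dense in $Y_\C$. Hence, if the sum in~\eqref{eq:indep} is almost surely constant, then the rational functions
\[
u_i=\langle\,\cdot\,,v_i\rangle/\langle\,\cdot\,,x^i\rangle
\]
have a constant sum on $Y_\C$.

The poles of $u_i$ lie in the hypersurface $D_i=\{\langle\,\cdot\,,x^i\rangle=0\}$. This hypersurface is invariant under the stabilizer $Q_i$ of the line $x^i$ in $G_\C$. The group $Q_i$ is parabolic, hence connected, so it preserves each irreducible component of $D_i$. For $i\ne j$, the groups $Q_i$ and $Q_j$ generate $G_\C$. So $D_i$ and $D_j$ have no common component.

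Since $\sum u_i$ is constant, each $u_i$ has no poles, and is therefore constant. As the law of $\xi_i$ gives no mass to hyperplanes, $v_i$ is a multiple of $x^i$. Since $v_i\perp x^i$, we get $v_i=0$ for every $i$. This proves~\eqref{eq:indep}. \qed

\section{Fourier decay and limit theorems}\label{s:appl}

The consequences of the uniform spectral gap follow by Fourier analysis.

\subsection{Proof of Theorem~\ref{thmB}}

The strategy is to linearize the maps and to average over their derivative. It goes back to Li~\cite{Li18}, and is also used in~\cite{ARW}.

By~\cite[\S1.5]{BM} there are finitely many ergodic stationary measures, with pairwise disjoint invariant supports. So we may assume that $\nu$ is ergodic, with exponent $\lambda<0$. The restriction of $f$ to $\operatorname{supp}\nu$ is uniquely ergodic, so $\frac1n\E S_n\to\lambda$ uniformly on this set. By Lemma~\ref{lem:mom}, for every $\varepsilon>0$ the probability $\PP(|S_n(x)-n\lambda|>\varepsilon n)$ is exponentially small, uniformly in $x\in\operatorname{supp}\nu$.

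Let $\Gamma=1+2/\gamma_0$, with $\gamma_0$ as in~\eqref{eq:GKM}, and fix a small $\varepsilon>0$. Given a large $|k|$, choose integers $n$ and $n'$ with
\[
n'=\big\lceil(\Gamma+6)\varepsilon n/|\lambda|\big\rceil,\qquad|k|\,e^{\lambda(n+n')}\asymp e^{(\Gamma+3)\varepsilon n}.
\]
Then $n\asymp\log|k|$. So it is enough to show that the Fourier coefficient is exponentially small in $n$.

Partition $\Sone$ into $\lceil e^{\varepsilon n}\rceil$ arcs $I$ of equal length. Let $\pi=\sum_I\nu(I)^{-1}\,\nu|_I\times\nu|_I$, where the sum is over the arcs of positive measure. This is a probability measure. By stationarity and the Cauchy--Schwarz inequality,
\[
\Big|\int e^{2\pi ikx}\,d\nu\Big|^2\le\int\E\cos\big(2\pi k(x_{n+n'}-y_{n+n'})\big)\,d\pi(x,y).
\]
By the H\"older regularity of $\nu$, the pairs with $d(x,y)\le e^{-2\varepsilon n/\gamma_0}$ have $\pi$-measure at most $Ce^{-\varepsilon n}$. Fix one of the other pairs, with $x\in\operatorname{supp}\nu$.

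By~\eqref{eq:Sigma}, outside an event of exponentially small probability we have $\Sigma_{0,n'}(x)\le e^{\varepsilon n}/10$ and $|S_{n'}(x)-n'\lambda|\le\varepsilon n$. In that case~\eqref{eq:dist} shows that $u=d(x_{n'},y_{n'})$ satisfies
\[
\tfrac12e^{\lambda n'-\Gamma\varepsilon n}\le u\le2e^{\lambda n'} .
\]
Condition on $\F_{n'}$, and put $S=\log|f'_{n',n'+n}(x_{n'})|$. Outside another event of exponentially small probability, $\Sigma_{n',n'+n}(x_{n'})\le e^{\varepsilon n}$ and $|S-n\lambda|\le\varepsilon n$. Then~\eqref{eq:dist} and the choice of $n'$ give
\[
|k|\,d(x_{n+n'},y_{n+n'})=|k|ue^S\big(1+O(e^{\varepsilon n}u)\big)=|k|ue^S+O(e^{-\varepsilon n}).
\]

Let $\vartheta:\R\to[0,1]$ be a smooth function, equal to $1$ on $[-\varepsilon n,\varepsilon n]$ and supported in the $1$-neighborhood of this interval, with derivatives bounded independently of $n$. It remains to bound the conditional expectation of $h(S)$, where
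\[
h(s)=\vartheta(s-n\lambda)\cos(2\pi kue^s).
\]
On the support of $h$ we have $C^{-1}e^{2\varepsilon n}\le|k|ue^s\le Ce^{(\Gamma+4)\varepsilon n}$. Let $\hat h(b)=\int h(s)e^{-ibs}\,ds$. Integration by parts gives
\[
|\hat h(b)|\le Cne^{-2\varepsilon n}\ \text{ for }|b|\le1,\qquad|\hat h(b)|\le C_j\,n\,e^{j(\Gamma+4)\varepsilon n}|b|^{-j}\ \text{ for all }j\ge1 .
\]
Take $j$ larger than the exponent of $1+|b|$ in~\eqref{eq:gap} by at least two. By Theorem~\ref{thmA},
\[
\big|\E[h(S)\mid\F_{n'}]\big|=\frac1{2\pi}\Big|\int\hat h(b)\,P_{ib}^n1(x_{n'})\,db\Big|\le Cne^{-2\varepsilon n}+Cne^{j(\Gamma+4)\varepsilon n}\tau^n .
\]
Neither $j$ nor $\tau$ depends on $\varepsilon$. So the right-hand side is exponentially small if $\varepsilon$ is small enough. \qed

\subsection{Proof of Corollary~\ref{corI}}

In both cases $P$ has a spectral gap~\cite[\S\S1.10--1.11]{BM}. By perturbation theory~\cite{HH}, for $z$ near $0$,
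\[
P_z^n1=e^{n\Lambda(z)}\phi_z+O(\tau^n),\qquad\Lambda(z)=\lambda z+\tfrac12\sigma^2z^2+O(z^3),
\]
where $\phi_z$ is holomorphic in $z$ and $\phi_0=1$. Fix $b_0$ so small that this expansion holds for $|z|\le2b_0$.

(a) For $\psi\in C_c^\infty(\R)$, Fourier inversion gives
\[
\E\,\psi\Big(\frac{S_n(x)-n\lambda-u}h\Big)=\frac h{2\pi}\int\hat\psi(hb)\,e^{-ib(n\lambda+u)}P_{ib}^n1(x)\,db .
\]
By~\eqref{eq:gap}, the frequencies $|b|\ge b_0$ contribute $O(h^{-C}\tau^n)$. This is $o(h/\sqrt n)$ if $h\ge e^{-c_0n}$ and $c_0$ is small. For the frequencies $|b|\le b_0$, substitute $b=t/\sqrt n$ and use dominated convergence. They contribute
\[
\frac h{\sigma\sqrt{2\pi n}}\Big(e^{-u^2/(2\sigma^2n)}\int\psi+o(1)\Big).
\]
Approximating the indicator function of $[0,1]$ from above and below gives (a).

(b) Replacing $c$ by $-c$ if necessary, assume that $\lambda>0$. Put $\tilde\psi(z)=\int\psi(s)e^{-zs}\,ds$. For small $c_0>0$, the series $U(z)=\sum_nP_z^n1(x)$ converges on the line $\operatorname{Re}z=-c_0$, and
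\[
\sum_{n\ge0}\E\,\psi(S_n(x)-u)=\frac1{2\pi i}\int_{\operatorname{Re}z=-c_0}\tilde\psi(z)\,e^{-zu}\,U(z)\,dz .
\]
By~\eqref{eq:gap} and the expansion above, $U$ extends meromorphically to the strip $|\operatorname{Re}z|\le c_0$, with polynomial growth in $\operatorname{Im}z$. Its only pole is a simple pole at $0$, with residue $-1/\lambda$. Since $\tilde\psi$ decays rapidly in the strip, we may move the line of integration to $\operatorname{Re}z=c_0$. This gives (b). \qed

\appendix
\section{Two probabilistic lemmas}\label{s:app}

\begin{lem}\label{lem:mom}
Let $(U_t)$ be a positive process adapted to $(\F_t)$. Suppose that $|\log(U_{t+1}/U_t)|\le C_0\log\ell_t$, and that $\E[\log(U_{t+j_0}/U_t)\mid\F_t]\le-1$ for some $j_0$ and all $t$. Then for every small $\gamma>0$ there are $C>0$ and $q<1$ such that
\[
\E[(U_{t+j}/U_t)^\gamma\mid\F_t]\le Cq^j\qquad\text{for all }t,j .
\]
The constants depend only on $\gamma$, $C_0$, $j_0$ and the law of $\ell$.
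\end{lem}

\begin{proof}
The inequality $e^v\le1+v+v^2e^{|v|}$ and the moment of $\ell$ give $\E[(U_{t+j_0}/U_t)^\gamma\mid\F_t]\le1-\gamma+C\gamma^2$. This is less than one for small $\gamma$. Iterate, and bound the remaining fewer than $j_0$ steps by the moment of $\ell$.
\end{proof}

\begin{lem}\label{lem:cover}
For $0\le s<t\le n$, let $E(s,t)\in\F_t$ be events with $\PP(E(s,t)\mid\F_s)\le C_0e^{-\chi(t-s)}$. Let $\mathcal U_J$ be the union of the integer intervals $[s,t]$ such that $t-s\ge J$ and $E(s,t)$ occurs. For every $\varepsilon>0$ there is $J=J(\varepsilon,C_0,\chi)$ such that
\[
\PP(\#\,\mathcal U_J\ge\varepsilon n)\le e^{-\chi\varepsilon n/16}.
\]
\end{lem}

\begin{proof}
A finite family of intervals has a pairwise disjoint subfamily that covers at least half of its union. So if $\#\,\mathcal U_J\ge\varepsilon n$, there is a disjoint subfamily with $\sum(t-s)\ge\varepsilon n/4$. By successive conditioning, the events of a given disjoint family all occur with probability at most $\prod C_0e^{-\chi(t-s)}$. Summing over the families gives
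\[
\PP(\#\,\mathcal U_J\ge\varepsilon n)\le e^{-\chi\varepsilon n/8}\Big(1+\sum_{j\ge J}C_0e^{-\chi j/2}\Big)^n .
\]
It remains to take $J$ large.
\end{proof}

\end{document}
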